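\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\eps{\varepsilon}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}^1}
\def\M{\mathcal{M}}
\def\Ln{\mathcal{L}}

\begin{document}

\title[Three revolutions and the lower density]
{Three revolutions are no worse than one on a regular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jaye and Nazarov constructed a purely unrectifiable measure for which the
singular integral with kernel $\bar z/z^2$ is bounded, and asked for an
Ahlfors-David regular example. We show that their theorem remains true
with a lower density that degenerates arbitrarily slowly, and that this is
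optimal: a regular measure for which this operator is bounded is uniformly
rectifiable.
\end{abstract}

\maketitle

\section{Introduction}

A non-zero Borel measure $\mu$ in $\C$ is \emph{AD-regular} if, for some $C_0$,
$$C_0^{-1}r\le \mu(B(\xi,r))\le C_0r\quad\text{for }\xi\in\supp(\mu),\ 0<r\le\diam\supp(\mu).$$
A finite measure is \emph{$1$-dimensional} if its support has finite length
and the upper bound holds for all discs. It is \emph{purely unrectifiable}
if its support meets every rectifiable curve in a set of zero length. Put
$$K(z)=\frac{\bar z}{z^2},\qquad T_\mu(f)(z)=\int K(z-\xi)f(\xi)\,d\mu(\xi).$$
Boundedness in $L^2(\mu)$ means uniform boundedness of the truncated operators.

For the Cauchy kernel $\tfrac1z$, boundedness forces rectifiability. This is
due to Mattila, Melnikov and Verdera \cite{MMV} for AD-regular measures,
and to David and L\'eger \cite{Leg} in general. The curvature method behind
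these results has been extended to some real kernels in \cite{CMPT,CMT}.
The AD-regular problem for the Riesz transforms was solved in codimension
one by Nazarov, Tolsa and Volberg \cite{NTV}, and a solution in the remaining
codimensions is given in the recent preprint \cite{OAI}. In the opposite
direction, Huovinen \cite{Huo2} found a real odd homogeneous kernel that
behaves well on a purely unrectifiable AD-regular set.

For the kernel $K$, Jaye and Nazarov \cite{JN} constructed a $1$-dimensional
purely unrectifiable probability measure with
\begin{equation}\label{bdd}
\|T_\mu(1)\|_{L^\infty(\C\setminus\supp(\mu))}<\infty.
\end{equation}
Their construction was carried to higher dimensions by Mateu and Prat
\cite{MP}, and to even kernels by Jaye and Vempati \cite{JV}. The stronger
assumption that the principal values exist does imply rectifiability, by
Huovinen \cite{Huo1} when the lower density is positive, and by Jaye and
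Merch\'an \cite{JM} in general. The measure in \cite{JN} is far from
AD-regular, and the authors asked for an AD-regular example. As far as we
know, the question has remained open. We determine exactly which lower
bounds an example can satisfy.

\begin{thm}\label{thm1}
Let $\theta:(0,1]\to(0,1]$ be non-decreasing. There is a $1$-dimensional
purely unrectifiable probability measure $\mu$ satisfying \eqref{bdd} and,
for some $c>0$,
$$\mu(B(\xi,r))\ge c\,\theta(r)\,r\quad\text{for all }\xi\in\supp(\mu),\ 0<r\le1,$$
if and only if $\theta(r)\to0$ as $r\to0$.
\end{thm}

The existence part refines the construction of \cite{JN}. The other part
follows at once from the next theorem, which takes up most of the paper.

\begin{thm}\label{thm2}
Let $\mu$ be AD-regular. Suppose that $T_\mu$ is bounded in $L^2(\mu)$, or
that $\mu$ is finite and satisfies \eqref{bdd}. Then $\supp(\mu)$ is
contained in an AD-regular curve, that is, $\mu$ is uniformly rectifiable.
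\end{thm}

The converse for $L^2$ boundedness is a theorem of David \cite{Dav}. Thus on
AD-regular measures, $T_\mu$ is bounded exactly when the Cauchy transform is.

In place of the positivity of curvature, we use a family of conservation laws
that couple $K$ to the Cauchy kernel. They yield a sequence of approximate
martingales, which reduces Theorem \ref{thm2} to the classification of the
measures that obey all of the laws. That is done by analytic continuation of
the inverse of the Cauchy transform. Reducing a rectifiability problem to a
rigidity statement by compactness is the strategy of \cite{NTV,JN2}. The
laws resemble the entropies of a scalar conservation law, and the reduction
is similar in spirit to the one in \cite{DOW}.

\section{Notation}
\begin{itemize}
\item Given an AD-regular measure $\mu$, we write $E=\supp(\mu)$,
$\Omega=\C\setminus E$ and $d_E(z)=\dist(z,E)$. The constants $C,c>0$ depend
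on $C_0$ and on the assumed bound for $T_\mu$, unless we say otherwise.
\item We set $\mu_{\xi,r}=\frac1r\mu(\xi+r\,\cdot)$ for $\xi\in E$. A
\emph{tangent measure} at $\xi$ is a weak limit of these along a sequence
$r\to0$. A \emph{line measure} is a positive multiple of length on a line.
\item \emph{Cubes} are the dyadic cubes of David and Christ \cite{Dav,Chr}.
They form nested partitions of $E$. A cube $Q$ of generation $k$ has
$\ell(Q)=2^{-k}$, diameter and measure comparable to $\ell(Q)$, and a centre
$z_Q$ with $\dist(z_Q,E\setminus Q)\ge c\ell(Q)$. For some $\kappa\in(0,1)$,
the points within $s\ell(Q)$ of both $Q$ and $E\setminus Q$ have measure at
most $Cs^\kappa\mu(Q)$ if $s\le 1$. We fix $z_Q^*\in B(z_Q,\ell(Q))$ with
$d_E(z_Q^*)\ge c\ell(Q)$.
\end{itemize}
Besides the $T(1)$ theorem and classical facts about martingales and Brownian
motion, we use three results.

(F1) \cite{MMV} If the Cauchy transform is bounded in $L^2(\mu)$ and $\mu$ is
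AD-regular, then $E$ lies in an AD-regular curve.

(F2) \cite{MM} Let $\nu$ be a finite measure in $\C$ and $\Gamma$ a Lipschitz
graph. The principal value of the Cauchy integral of $\nu$ exists $\H$-a.e.\
on $\Gamma$. The maximal truncated Cauchy integral exceeds $t$ on a subset of
$\Gamma$ of length at most $C\nu(\C)/t$, where $C$ depends only on the slope
of $\Gamma$.

(F3) \cite[Corollary I]{AAM} If $\mu$ is AD-regular and $\Omega$ is connected,
then a subset of $E$ that has zero length and lies on a Lipschitz graph has
zero harmonic measure in $\Omega$.

\section{Balanced measures}

Let $\mu$ be AD-regular. Define its potentials in $\Omega$ by
$$a(z)=-\frac1\pi\int K(z-\xi)\,d\mu(\xi),\qquad b(z)=\frac1\pi\int\frac{d\mu(\xi)}{z-\xi}.$$
If $\mu$ is infinite, they are defined up to additive constants, by subtracting
from each kernel its value at a base point. The two kernels are the
derivatives of $\bar z/z$, so $\bar\partial a=\partial b$ and
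$\bar\partial b=\mu$ as distributions in $\C$. We have
$|\nabla a|+|\nabla b|\le C/d_E$, and for $\xi\in E$ and $z,z'\in B(\xi,r)$,
\begin{equation}\label{log}
|a(z)-a(z')|+|b(z)-b(z')|\le C\log\frac{Cr}{\min(d_E(z),d_E(z'))}.
\end{equation}
The set $\{z\in B(\xi,r):d_E(z)<sr\}$ has area at most $Csr^2$ for
$r\le\diam E$. Hence $a\,dz+b\,d\bar z=dw$ for a function $w$ continuous in
$\C$. Also, there is $\lambda_0>0$ such that for complex
$|\lambda|\le\lambda_0$ the forms
$$\alpha_\lambda=e^{\lambda b}(d\bar z+\lambda a\,dz),\qquad \beta_\lambda=e^{\lambda b}\,dz$$
have coefficients in $L^4_{\rm loc}(\C)$. Both are closed in $\Omega$, since
there $b$ is holomorphic and $\bar\partial a=b'$.

We call an AD-regular measure with unbounded support \emph{balanced} if there
is a function $q$, holomorphic near $0$ with $q(0)=0$, such that
$\alpha_\lambda-q(\lambda)\beta_\lambda$ is closed in the whole plane, as a
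distribution, for all small $\lambda$.

Adding a constant to $b$ does not change $q$, and adding a constant $t$ to $a$
adds $t\lambda$ to $q$. So $q''$ depends only on $\mu$, and it is the same for
all the measures $\mu_{\xi,r}$. Rotations and positive multiples of balanced
measures are balanced.

If AD-regular measures with a common $C_0$ converge weakly, then their supports
converge locally. By \eqref{log}, so do their forms in $L^1_{\rm loc}$, once
the potentials are normalized at a point off the limiting support. The
proportionality of $d\alpha_\lambda$ and $d\beta_\lambda$ extends by
analyticity to $|\lambda|<\lambda_0$. Therefore a non-zero limit of balanced
measures is balanced, and the functions $q''$ converge.

For length on $\R$ we may take $b=\mp i$ and $a=\pm i$ in the upper and lower
half-planes. Equating the tangential parts of $\alpha_\lambda-q\beta_\lambda$
on the two sides gives $q=1-\lambda\cot\lambda$. For the line measure with
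density $\rho$ and unit direction $v$, it follows that
$$q(\lambda)=\bar v^2\bigl(1-\lambda\rho\bar v\cot(\lambda\rho\bar v)\bigr)
=\tfrac13\rho^2\bar v^4\lambda^2+\tfrac1{45}\rho^4\bar v^6\lambda^4+\cdots.$$
In particular, \emph{$q''$ determines the density and the direction of a line
measure}. The heart of the paper is the following statement, proved in
Sections \ref{rect}--\ref{noline}.

\begin{prop}\label{rigid}
Every balanced measure is a line measure.
\end{prop}

We shall need an explicit form of the balance condition when $q$ is that of a
line. Put $\eta=\bar z-z=-2i\,\Im z$ and $h^\pm=a\pm i-\eta b'$. The functions
$h^\pm$ are holomorphic in $\Omega$. For a holomorphic function $\Phi$, set
$$\omega^\pm[\Phi]=\Phi(b\pm i)\,d\eta+\Phi'(b\pm i)(a\pm i)\,dz
=d\bigl(\eta\,\Phi(b\pm i)\bigr)+\Phi'(b\pm i)h^\pm dz.$$

\begin{lem}\label{trig}
Let $\mu$ be balanced with $q=1-\lambda\cot\lambda$. Let $\gamma$ be a piecewise
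smooth cycle that meets $E$ in at most finitely many points, and on which $b$ is
bounded and $a$ is integrable. Then
$\int_\gamma\omega^+[\Phi]=\int_\gamma\omega^-[\Phi]$ for all entire $\Phi$. In
particular, if $\gamma\subset\Omega$, then for all entire $\Psi$,
\begin{equation}\label{shift}
\int_\gamma\Psi(b+i)h^+dz=\int_\gamma\Psi(b-i)h^-dz.
\end{equation}
\end{lem}

\begin{proof}
For $\Phi(s)=e^{\lambda s}$, direct calculation gives
$\omega^+[\Phi]-\omega^-[\Phi]=2i\sin\lambda\,(\alpha_\lambda-q\beta_\lambda)$.
For small $\lambda$ this form has a primitive in $W^{1,4}_{\rm loc}(\C)$, which
is continuous in $\C$ and smooth in $\Omega$. So its integral over $\gamma$
vanishes. Expanding in $\lambda$ gives the claim for polynomials, and hence for
entire functions.
\end{proof}

\section{Periods over cubes}\label{periods}

In this section $\mu$ is any AD-regular measure. Let $\omega$ be a locally
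integrable $1$-form in $\C$ that is smooth and closed in $\Omega$. For a
compactly supported Lipschitz function $\varphi$, put
$$\langle\omega,\varphi\rangle=\frac i2\int_\C d\varphi\wedge\omega.$$
This depends only on $\varphi|_E$. Indeed, if $\varphi=0$ on $E$, cutting
$\varphi$ off at distance $s$ from $E$ bounds the pairing by a multiple of the
integral of $|\omega|$ over $\{d_E<s\}\cap\supp\varphi$, which tends to zero.
Note that $\langle b\,dz,\varphi\rangle=\int\varphi\,d\mu$.

For a bounded function $g$ on $E$, let $g_k(\xi)$ be its average with respect to
the measure $(1-2^k|\xi-\cdot|)_+\,d\mu$.

\begin{lem}\label{pair}
Suppose that $|\omega|\le(\ell(Q)/d_E)^{\kappa/2}$ in $B(z_Q,C\ell(Q))$, and
that $\varphi$ is Lipschitz. Then the limit
$\langle\omega,\varphi1_Q\rangle:=\lim_k\langle\omega,(\varphi1_Q)_k\rangle$
exists, and
$$|\langle\omega,\varphi1_Q\rangle|\le C\ell(Q)\bigl(\sup\nolimits_Q|\varphi|+\ell(Q)\|\varphi\|_{\rm Lip}\bigr).$$
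\end{lem}

\begin{proof}
Normalize $\ell(Q)$ and the last bracket to be $1$, and let $g=\varphi1_Q$. Then
$|\langle\omega,g_0\rangle|\le C$. A partition of unity splits $g_{k+1}-g_k$
into $O(2^k)$ pieces, each extending to a function supported in a disc of radius
$C2^{-k}$. The $O(2^{k(1-\kappa)})$ pieces close to both $Q$ and $E\setminus Q$
are $C2^k$-Lipschitz, and the others are $C$-Lipschitz. The integral of
$|\omega|$ over each disc is at most $C2^{-2k+k\kappa/2}$. Hence
$|\langle\omega,g_{k+1}-g_k\rangle|\le C2^{-k\kappa/2}$.
\end{proof}

The extended pairing is linear. The same estimate shows that
$\langle\omega,\varphi_k\rangle\to\langle\omega,\varphi\rangle$ for Lipschitz
$\varphi$, so it agrees with the original one. Define
$$\phi_Q(\lambda)=\frac{\langle\beta_\lambda,1_Q\rangle}{\lambda},\qquad
q_Q(\lambda)=\frac{\langle\alpha_\lambda,1_Q\rangle}{\langle\beta_\lambda,1_Q\rangle}
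=\sum_{n\ge1}q_Q^{(n)}\lambda^n,\qquad b_Q=\frac{\phi_Q'(0)}{\mu(Q)}.$$
Here $\phi_Q(0)=\mu(Q)$, and $q_Q(0)=0$ because $\langle dw,1_Q\rangle=0$. Apply
\eqref{log} and Lemma \ref{pair} with the potentials normalized to vanish at
$z_Q^*$. After decreasing $\lambda_0$, we find for $|\lambda|\le\lambda_0$ that
\begin{equation}\label{size}
\Bigl|\frac{\phi_Q(\lambda)e^{-\lambda b(z_Q^*)}}{\mu(Q)}-1\Bigr|\le\frac12,
\qquad |q_Q(\lambda)-\lambda a(z_Q^*)|\le C.
\end{equation}
Thus $b_Q=b(z_Q^*)+O(1)$ and $q^{(1)}_Q=a(z_Q^*)+O(1)$, while
$|q_Q^{(n)}|\le C^n$ for $n\ge2$.

If a cube $R$ is partitioned into finitely many cubes $S$, then
\begin{equation}\label{add}
\sum_S\phi_S=\phi_R\qquad\text{and}\qquad\sum_S\phi_S\,(q_S-q_R)=0.
\end{equation}
The coefficients of $\lambda$ show that $b_Q$ and $q_Q^{(1)}$ are martingales
with respect to $\mu$. Their increments are bounded. If $\xi\in Q\subset R$ and
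$B_R=B(z_R,C\ell(R))$ with $C$ large, the standard kernel estimates give
\begin{equation}\label{trunc}
\pi(b_Q-b_R)=\int_{B_R\setminus B(\xi,\ell(Q))}\frac{d\mu(\xi')}{\xi-\xi'}+O(1).
\end{equation}
The same formula holds for $q_R^{(1)}-q_Q^{(1)}$ with the kernel $K$.

Given a cube $R$ and an integer $M$, call a pair $(\xi,r)$ with $\xi\in E$ and
$Mr\le\ell(R)$ \emph{calm} if $|q_Q^{(n)}-q_R^{(n)}|\le1/M$ for all $n\le M$ and
all cubes $Q$ that meet $B(\xi,Mr)$ and satisfy $r/M\le\ell(Q)\le r$.

\begin{lem}\label{calm}
Assume Proposition \ref{rigid}. There is $M=M(C_0)$ with the following property.
For every cube $R$ there is a line $L$ through $0$ such that, for each calm pair,
$E\cap B(\xi,r)$ lies within $r/10$ of $\xi+L$.
\end{lem}

\begin{proof}
Suppose that this fails for each $M$, with some measure and some cube $R$. Along
a subsequence, the functions $q_R''$ converge. Take any sequence of calm pairs,
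rescale so that $(\xi,r)=(0,1)$, and pass to a weakly convergent subsequence of
the measures. With the potentials normalized at a point off the limiting support,
$q_R^{(1)}$ is bounded, so we may assume that $q_R\to q$. For a test function
$\varphi$ and a fixed $k$, Lemma \ref{pair} gives
$$\langle\alpha_\lambda-q_R\beta_\lambda,\varphi\rangle
=\lambda\sum_{\ell(Q)=2^{-k}}\varphi(z_Q)\,\phi_Q\,(q_Q-q_R)+O_\varphi(2^{-k/2}).$$
The sum tends to zero as $M\to\infty$, by calmness and \eqref{size}. Letting
$k\to\infty$, we see that the limiting measure is balanced, so it is a line
measure. Its direction is determined by $\lim q_R''$, and is therefore the same
for all sequences of calm pairs. This direction serves as $L$ for large $M$,
which is a contradiction.
\end{proof}

\section{The boundedness of the Cauchy transform}

We now deduce Theorem \ref{thm2} from Proposition \ref{rigid}. Fix a cube $R_0$
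and a much smaller \emph{bottom} generation. No constant will depend on these
choices. Let $M$ be given by Lemma \ref{calm}, and let $A$ be large. For
$R\subset R_0$, let $\mathcal S(R)$ consist of the maximal cubes $S\subset R$
that either satisfy $|b_S-b_R|>A$ or belong to the bottom generation. These
partition $R$, and $|b_S-b_R|\le A+C$ for each of them.

\begin{lem}\label{cost}
There are $A$ and $\eps>0$ such that, if
$$\sum_{n\le M}\sum_{S\in\mathcal S(R)}|q_S^{(n)}-q_R^{(n)}|^2\mu(S)\le\eps\mu(R),$$
then the cubes $S\in\mathcal S(R)$ with $|b_S-b_R|>A$ have total measure at most
$\mu(R)/2$.
\end{lem}

Let us first finish the proof of the theorem. For $\xi\in R_0$, let
$R_0(\xi)=R_0$, and let $R_{m+1}(\xi)$ be the cube of $\mathcal S(R_m(\xi))$
containing $\xi$. Put
$$\Delta_m^{(n)}=q^{(n)}_{R_{m+1}}-q^{(n)}_{R_m},\qquad
\mathcal V_n=\frac1{\mu(R_0)}\sum_{m<N}\int_{R_0}|\Delta^{(n)}_m|^2d\mu.$$
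The hypothesis on $T_\mu$ is used only to see that $\mathcal V_1\le C$. Under
\eqref{bdd} the martingale $q^{(1)}_Q$ is bounded. Under $L^2$ boundedness, its
total increment from $R_0$ to the bottom has mean square at most $C$, by the
analogue of \eqref{trunc}.

Let $n\ge2$. By \eqref{size}, for $S\in\mathcal S(R)$ the function
$\phi_S\mu(R)/(\phi_R\mu(S))$ is bounded by $C(A)$ in $|\lambda|\le\lambda_0$. It
equals $1$ at the origin. So the coefficient of $\lambda^n$ in \eqref{add},
divided by $\phi_R$, gives
$$\Bigl|\int_R\Delta_m^{(n)}d\mu\Bigr|\le C(A,n)\sum_{j<n}\int_R|\Delta_m^{(j)}|\,d\mu$$
for each cube $R$ of the form $R_m(\xi)$. Now integrate the identity
$$|\Delta_m^{(n)}|^2=|q^{(n)}_{R_{m+1}}|^2-|q^{(n)}_{R_m}|^2
-2\Re\bigl(\overline{q^{(n)}_{R_m}}\,\Delta_m^{(n)}\bigr)$$
and sum over $m<N$. Since $|q_Q^{(n)}|\le C^n$, the Cauchy--Schwarz inequality
yields
$$\mathcal V_n\le C(A,n)\Bigl(1+\sum_{j<n}\sqrt{N\mathcal V_j}\Bigr).$$
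By induction, $\mathcal V_n\le C(A,n)N^{1-2^{1-n}}=o(N)$ for every $n$.

Let $F_m$ be the set where $R_m(\xi)$ is not a bottom cube. These sets decrease.
If a cube $R_m(\xi)\subset F_m$ satisfies the hypothesis of Lemma \ref{cost}, then
half of it lies in $F_m\setminus F_{m+1}$. The remaining cubes are controlled by
the numbers $\mathcal V_n$. Consequently
$$N\mu(F_N)\le\sum_{m<N}\mu(F_m)\le\Bigl(2+\eps^{-1}\sum_{n\le M}\mathcal V_n\Bigr)\mu(R_0).$$
Fix $N$ so large that $\mu(F_N)\le\mu(R_0)/2$. For $\xi\in R_0\setminus F_N$ we
have $|b_Q-b_{R_0}|\le N(A+C)$ for every cube $Q\ni\xi$ between $R_0$ and the
bottom. As $R_0$ is arbitrary, the John--Nirenberg iteration shows that the
martingale $b_Q$ lies in dyadic BMO. By \eqref{trunc} and the $T(1)$ theorem, the
Cauchy transform is bounded in $L^2(\mu)$. Theorem \ref{thm2} follows from (F1).

\begin{proof}[Proof of Lemma \ref{cost}]
Let $\mathcal T$ be the family of cubes $Q\subset R$ that contain a cube of
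$\mathcal S(R)$. Call $Q\in\mathcal T$ \emph{bad} if
$|q_Q^{(n)}-q_R^{(n)}|>1/M$ for some $n\le M$. By \eqref{add},
$q_Q-q_R=\sum_{S\subset Q}(\phi_S/\phi_Q)(q_S-q_R)$, and
$|\phi_S/\phi_Q|\le C(A)\mu(S)/\mu(Q)$. Hence the maximal bad cubes have total
measure at most $C(A,M)\sqrt\eps\,\mu(R)$.

Remove from $R$ the discs $B(z_Q,CM^2\ell(Q))$ for these maximal cubes $Q$, and
the points within $\delta\ell(R)$ of $E\setminus R$. We fix $\delta=\delta(C_0)$
small, and shall choose $\eps$ last, so that at most a quarter of $\mu(R)$ is
removed. Let $G$ be the set of remaining points that lie in a cube
$S\in\mathcal S(R)$ with $|b_S-b_R|>A$. It suffices to show that
$\mu(G)\le\mu(R)/4$.

For $\xi\in G$, let $\ell(\xi)$ be the side length of the largest cube
$Q\subset R$ that contains $\xi$ and satisfies $|b_Q-b_R|>A/2$. Put
$r_0=\delta\ell(R)/(2M)$. If $A$ is large in terms of $M$, then
$M\ell(\xi)\le r_0$ by \eqref{log}. We claim that $(\xi,r)$ is calm whenever
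$M\ell(\xi)\le r\le r_0$. A cube $Q$ as in the definition of calmness lies in
$R$. Let $Q\subset Q'\subset R$. Comparing $Q'$ with the cube of the same
generation containing $\xi$, we get $|b_{Q'}-b_R|\le A/2+C\log M\le A$. Thus
$Q\in\mathcal T$. It is not bad, since $\xi$ was not removed. This proves the
claim.

Choose disjoint discs $B_j=B(\xi_j,M\ell(\xi_j))$, $\xi_j\in G$, whose five-fold
enlargements cover $G$. By Lemma \ref{calm}, any two centres within $r_0$ of each
other span a segment making an angle at most $\arcsin\frac1{10}$ with $L$. So all
the centres lie on $C(M)$ Lipschitz graphs of slope at most $1$. By
\eqref{trunc}, the maximal Cauchy integral of $\mu|_{B_R}$ exceeds $A-C(M)$
throughout each $B_j$. Therefore (F2) gives
$$\mu(G)\le C\sum_jM\ell(\xi_j)\le\frac{C(M)}{A-C(M)}\,\mu(R).$$
It remains to choose $A$ large, and then $\eps$ small.
\end{proof}

\section{Balanced measures with a rectifiable piece}\label{rect}

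\begin{lem}\label{piece}
If $\mu$ is balanced and $E$ meets a rectifiable curve in a set of positive
length, then $\mu$ is a line measure.
\end{lem}

\begin{proof}
At almost every point $\xi$ of any rectifiable subset of $E$, the measures
$\mu_{\xi,r}$ converge to a line measure. Its density and direction are determined
by $q''$. So we may assume that it is always length on $\R$, and that
$q=1-\lambda\cot\lambda$. A rectifiable arc in $E$ then has a horizontal tangent
almost everywhere, and is a horizontal segment. Closed connected sets of locally
finite length are arcwise connected, so every component of $E$ lies in a
horizontal line. By the growth bound, only finitely many components are full
lines.

Consider any rectifiable subset of $E$ of positive length. At almost every one of
its points $\xi$, the cones
$$\Gamma_\pm(\xi)=\{z\ne\xi:|\Re(z-\xi)|\le\pm\Im(z-\xi)\le s_0\}$$
lie in $\Omega$ for small $s_0$. By (F2) and the convergence of $\mu_{\xi,r}$, the
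function $b$ has limits $b_0(\xi)\mp i$ at $\xi$ within these cones. Hence we can
find $s_0>0$, $b_0\in\C$, and a compact subset $F$ of positive length and diameter
less than $s_0/2$, such that $\Gamma_\pm(\xi)\subset\Omega$ and
$|b-(b_0\mp i)|\le\frac12$ in $\Gamma_\pm(\xi)$ for all $\xi\in F$.

Join two points of $F$ by a path $\gamma_+$ made of two segments in their upper
cones, and by a similar path $\gamma_-$ in their lower cones. Lemma \ref{trig}
gives
$$\int_{\gamma_+}\omega^+[\Phi]-\int_{\gamma_+}\omega^-[\Phi]
=\int_{\gamma_-}\omega^+[\Phi]-\int_{\gamma_-}\omega^-[\Phi].$$
These four integrals involve $\Phi$ only in the discs of radius $\frac12$ centred
at $b_0$, $b_0-2i$, $b_0+2i$ and $b_0$ respectively. By Runge's theorem we may
prescribe $\Phi$ independently near the three disjoint discs. So
$\int_{\gamma_+}\omega^-[\Phi]=\int_{\gamma_-}\omega^+[\Phi]=0$ for all entire
$\Phi$.

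With $\Phi=1$ we see that $F$ lies in a horizontal line, which we take to be $\R$.
With $\Phi(s)=s$ we then get $\int_{\gamma_+}h^-dz=0$. Thus a primitive of $h^-$ in
the union of the upper cones has the same boundary value at all points of $F$. By
Privalov's uniqueness theorem, $h^-=0$ in the component of $\Omega$ containing the
upper cones. Likewise $h^+=0$ in the component containing the lower cones. Since
$h^+-h^-=2i$, these components are different. If a closed subset of the plane
separates two points, then so does one of its components. Hence $\R\subset E$.

It follows that every segment in $E$ lies in a full line contained in $E$. So $E$
consists of finitely many horizontal lines and a totally disconnected set $E'$.
Each component of $\Omega$ is a strip or a half-plane with $E'$ removed. Suppose
that $E'\ne\varnothing$. Then a point of $E'$ is surrounded by a Jordan polygon
$\gamma$ in one such component. Place the real axis on a line bounding that
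component. By the argument above, applied to this line, one of $h^\pm$ vanishes on
$\gamma$ and the other is a non-zero constant. Then \eqref{shift} with $\Psi(s)=s$
gives $\int_\gamma b\,dz=0$. This is absurd, since $\gamma$ encloses positive mass.

So $\mu$ is length on a finite union of lines, and $b'=0$. Then $a=i$ just above
each line and $a=-i$ just below it. As $a$ is constant between consecutive lines,
there is only one line.
\end{proof}

\section{Cutting a purely unrectifiable support}

Until the end of Section \ref{noline}, suppose that $\mu$ is balanced and is not a
line measure. Let $\M$ be the weak closure of $\{\mu_{\xi,r}:\xi\in E,\ r>0\}$. It
is compact and metrizable, and its members are balanced with the same $q''$. So
$\M$ contains at most one line measure $\Ln$. If it does, we normalize so that
$\Ln$ is length on $\R$ and $q=1-\lambda\cot\lambda$. By Lemma \ref{piece}, every
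other member of $\M$ has purely unrectifiable support. Such a support is totally
disconnected and has connected complement, on which $b$ is not constant.

Call $(\xi,r)$ \emph{$\eps$-rough} if $\mu_{\xi,r}$ is at distance at least $\eps$
from $\Ln$. If $\Ln$ does not exist, every pair is $1$-rough. Compactness gives the
following statement.

\begin{lem}\label{rough}
Let $(\xi,r)$ be $\eps$-rough. Then $\xi$ is surrounded by a Jordan polygon in
$B(\xi,r)$ on which $d_E\ge c(\eps)r$. If $z\in B(\xi,r)$ and $d_E(z)\ge\delta r$,
then the oscillation of $b$ is at least $c(\eps,\delta)$ on every continuum in
$B(z,d_E(z)/2)$ of diameter at least $d_E(z)/4$. Here the constants may depend on
$\mu$.
\end{lem}

Fix $\tau$ with $|\tau|=1$ and $\Re\tau\ne0$, and put $f=\Re(\tau b)$. A
\emph{lift} of a path is a path in $\Omega$ that $b$ maps onto it.

\begin{lem}\label{brown}
Let $Z_t$ be Brownian motion started in $\Omega$ and stopped on $E$. Almost surely,
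$b(Z_t)$ has no limit as $Z_t$ reaches $E$.
\end{lem}

\begin{proof}
The points $\xi$ at which $\mu_{\xi,r}\to\Ln$ as $r\to0$ lie on countably many
Lipschitz graphs. They form a set of zero length, since $E$ is purely
unrectifiable, and hence of zero harmonic measure by (F3). So almost surely the
exit point $\xi$ has, for some $\eps>0$, arbitrarily small $\eps$-rough scales. The
path crosses the corresponding polygons. Thus for some rational $c_1>0$ it visits,
arbitrarily close to the exit time, points $z$ such that $b$ oscillates by at least
$c_1$ on $B(z,d_E(z)/2)$. From such a point, since $|b'|\le C/d_E$, the conditional
probability that $b(Z_t)$ moves by $c_1/4$ before $Z_t$ leaves
$B(z,\frac34d_E(z))$ is bounded below. The conditional Borel--Cantelli lemma
completes the proof.
\end{proof}

By conformal invariance, $b(Z_t)$ is therefore a time change of a Brownian motion
run for \emph{infinite} time. This has two consequences.

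(B1) If $b'(z)\ne0$, then almost every Brownian path issuing from $b(z)$ has a lift
from $z$ for all time.

(B2) Almost surely, $Z_t$ does not reach $E$ within a set on which $f$ is bounded.
In particular, $f$ is unbounded below on each bounded component of $\{f<t\}$, as
otherwise optional stopping would give $f=t$ there.

\begin{lem}\label{tip}
Let $U$ be a Jordan domain with $\partial U\subset\Omega$ and
$U\cap E\ne\varnothing$. There is $\xi_0\in U\cap E$ such that $\Ln$ is not a
tangent measure at $\xi_0$, and $f(\xi_0-r\tau)\to-\infty$ as $r\to0^+$. The same
holds for every member of $\M\setminus\{\Ln\}$ in place of $\mu$.
\end{lem}

\begin{proof}
Let $\xi_0$ minimize $\Re(\bar\tau\xi)$ on $U\cap E$. The tangent measures at
$\xi_0$ are supported in $\{\Re(\bar\tau z)\ge0\}$, so none of them is $\Ln$. By
Lemma \ref{piece}, none of them is supported on the boundary of this half-plane.
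Hence
$$\int_U\frac{\Re(\bar\tau(\xi-\xi_0))}{|\xi-\xi_0|^2}\,d\mu(\xi)=\infty.$$
Since $-\pi f(z)=\int_U\Re(\bar\tau(\xi-z))|\xi-z|^{-2}d\mu(\xi)+O(1)$ near
$\xi_0$, Fatou's lemma gives the result.
\end{proof}

\begin{lem}\label{cut}
Let $x$ be a non-zero real linear function on $\C$, with $x=\Im$ if $\Ln$ exists.
There are a bounded open set $P$ with polygonal boundary in $\Omega$, and real
numbers $x_0$ and $t_1$, such that

{\rm(i)} $f>t_1$ on $\partial P$,

{\rm(ii)} $\overline P\cap\{x=x_0\}\subset\Omega$, and

{\rm(iii)} some component of $P\cap\{f<t_1-2\}$ contains, on each side of the line
$\{x=x_0\}$, points where $f$ is arbitrarily negative.
\end{lem}

\begin{proof}
Take a polygonal domain $U$ and a point $\xi_0$ as in Lemma \ref{tip}, and fix
$t_1<\min_{\partial U}f$. Let $\nu=\lim\mu_{\xi_0,r_k}$ be a tangent measure. Its
support is totally disconnected and does not lie in a line. So there are Jordan
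domains $U_1,U_2$ that meet $\supp(\nu)$, whose boundaries miss $\supp(\nu)$, and
such that the intervals $x(\overline{U_1})$ and $x(\overline{U_2})$ are disjoint.
By Lemma \ref{tip} for $\nu$, each $U_j$ contains a point $z_j$ where the function
$f$ of $\nu$ is smaller than its minimum on $\partial U_j$. Join $z_1$ to $z_2$ by
an arc that misses $\supp(\nu)$.

Transfer this picture by $z\mapsto\xi_0+r_kz$, with $k$ large. The inequalities
persist for the function $f$ of $\mu$. By \eqref{log} and Lemma \ref{tip},
$f<t_1-2$ on the arc and on $\partial U_j$. The component of
$\{f<\min_{\partial U_j}f\}$ containing $z_j$ lies in $U_j$, and $f$ is unbounded
below on it by (B2). These two components and the arc form a connected set
$W\subset U\cap\{f<t_1-2\}$. It has the property in (iii) for every $x_0$ in an
interval.

We claim that for almost every $x_0$, each point of $E\cap\{x=x_0\}$ is surrounded
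by arbitrarily small polygons in $\Omega$ on which $f>t_1$. Granting this, cover
the compact set $E\cap U\cap\{x=x_0\}$ by the interiors of finitely many such
polygons, each of diameter less than that of $W$. Remove their closures from $U$
to obtain $P$. Then $W\subset P$, and (i)--(iii) hold.

To prove the claim, first consider the points at which $\Ln$ is a tangent measure.
Each is the centre of a disc $B$ of radius $r\le1$ such that $\Im(E\cap5B)$ has
diameter at most $\eps r$. By the Vitali covering lemma, a bounded set of such
points has an image under $x=\Im$ of length $O(\eps)$, and so of length zero.

At every other point $\xi$, all small scales are $\eps$-rough for some $\eps>0$.
The martingale $\Re(\tau b_Q)$, $Q\ni\xi$, has bounded increments. So almost
everywhere it either converges or has upper limit $+\infty$. In the second case
Lemma \ref{rough} and \eqref{log} supply the required polygons. The first case
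occurs only on a null set of these $\xi$. Indeed, by the conditional
Borel--Cantelli lemma, almost every point of convergence has the following
property: for each $N$, if $Q\ni\xi$ is small enough, then
$|\Re(\tau(b_{Q'}-b_Q))|\le1$ for all descendants $Q'$ of $Q$ within $N$
generations. A limit of the measures $\mu_{z_Q,\ell(Q)}$ is then a member of
$\M\setminus\{\Ln\}$ whose function $f$ is bounded near $0$. This contradicts
Lemma \ref{tip}. Null subsets of $E$ have null images under $x$, so the claim
follows.
\end{proof}

Given such a cut, put $V=P\cap\{x>x_0\}$. Its oriented boundary $\gamma$ is a cycle
in $\Omega$. By (ii), we can fix $t_0<\min(t_1-2,\min_\gamma f)$ and $\delta>0$
such that
\begin{equation}\label{low}
|x-x_0|\ge\delta\quad\text{on }P\cap\{f\le t_0\}.
\end{equation}
We call the points of $P\cap\{f<t_0\}$ \emph{low}. By (i), a path in
$\{f\le t_1\}$ that meets $\gamma$ stays in $P$.

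\section{The case when $\M$ contains a line}\label{line}

Suppose that $\Ln$ exists. Take $\tau=e^{-i\pi/4}$ and a cut with $x=\Im$.
Translate so that $x_0=0$. Write $\Pi_t=\{\zeta:\Re(\tau\zeta)<t\}$, and define
$$J^\pm(\zeta)=\frac1{2\pi i}\int_\gamma\frac{h^\pm\,dz}{b-\zeta},\qquad\zeta\notin b(\gamma).$$
These functions are holomorphic in $\Pi_{t_0}$. By \eqref{shift},
$J^-(\zeta)=J^+(\zeta-2i)$ for large $|\zeta|$. Since $\Re(2i\tau)=\sqrt2$,
\begin{equation}\label{gain}
\text{if $J^+$ extends from $\Pi_{t_0}$ to $\Pi_t$, then $J^-$ extends to $\Pi_{t+1}$.}
\end{equation}
Call a level $t$ \emph{mixed} if some component of $P\cap\{f<t\}$ contains low
points on both sides of $\R$. The infimum $t^*$ of the mixed levels satisfies
$t_0\le t^*\le t_1-2$.

\begin{lem}\label{push}
The function $J^+$ extends holomorphically from $\Pi_{t_0}$ to $\Pi_{t^*}$.
\end{lem}

\begin{proof}
Let $t_0<t'<t<t^*$, where $t'$ is a regular value of $f$. By (B2), each component of
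$P\cap\{f<t\}$ contains low points. Let $\chi$ be equal, on each component, to the
common value of $1_V$ at its low points. Consider the open set
$$G=\{z\in P\setminus\R:\ f(z)<t,\ \chi(z)\ne1_V(z)\}.$$
On it $t_0\le f<t$. By (B2), Brownian motion started at $z\in G$ leaves $G$ at a
point of $\Omega$, where either $f=t$ or the path is on $\gamma$. Optional stopping
gives
$$t-f(z)\le(t-t_0)\,\mathbb P_z(Z\text{ reaches }\gamma\text{ before }E).$$
The right hand side tends to zero as $d_E(z)\to0$, because the AD-regularity of $E$
makes $\Omega$ regular for the Dirichlet problem. So $G\cap\{f<t'\}$ is relatively
compact in $\Omega$. Changing $1_V$ to $\chi$ on $P\cap\{f<t'\}$ therefore replaces
$\gamma$ by a cycle that is homologous to it in $\Omega$ and lies in $\{f\ge t'\}$.
Integration over this cycle extends $J^+$ to $\Pi_{t'}$.
\end{proof}

By \eqref{gain}, $J^-$ extends to $\Pi_{t^*+1}$. But the level $t^*+1$ is mixed. So
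there is a path $\sigma:[0,1]\to P\cap\{f<t^*+1\}$ joining low points on opposite
sides of $\R$. We may assume that it avoids the zeros of $b'$, and that
$b(\sigma(0))$ is not a critical value.

Run a Brownian motion $\zeta_s$ from $b(\sigma(0))$. Almost surely it avoids the
critical values of $b$. By (B1) and the Markov property, almost surely it lifts for
all later time from every preimage of $\zeta_s$, for every rational $s$. So every
local lift continues for all later time. With positive probability, $\zeta_s$
follows $b\circ\sigma$ on $[0,1]$ so closely that it stays in $\Pi_{t^*+1}$, ends in
$\Pi_{t_0}$, and has a lift joining low points on opposite sides of $\R$. Fix a
path with all of these properties.

Near a non-critical value, only finitely many branches $z_j(\zeta)$ of $b^{-1}$
pass through $\gamma$. By the residue theorem,
$J^-(\zeta)-\sum_j1_V(z_j)h^-(z_j)z_j'$ is holomorphic there. Hence only finitely
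many lifts meet $\gamma$ during the time interval $[0,1]$, and the analytic
continuation of $J^-$ along our path is
$$J^-(\zeta)+\sum_jn_jh^-(z_j(\zeta))z_j'(\zeta).$$
Here the $z_j$ are the branches of $b^{-1}$ near $\zeta_1$ at which these lifts end,
and $n_j$ is the value of $1_V$ on the lift just before it first meets $\gamma$,
minus the value at its end. Discard the terms with $n_j=0$. At least one term
remains. Each remaining lift ends at a low point, which lies below $\R$ if $n_j=1$
and above $\R$ if $n_j=-1$.

Since $J^-$ is single valued in $\Pi_{t^*+1}$, the sum vanishes identically. Recalling
the definition of $h^-$, we obtain
\begin{equation}\label{relation}
\sum_jn_j\bigl(a(z_j)-i\bigr)z_j'=\sum_jn_j\,\eta(z_j).
\end{equation}
Now run a new Brownian motion from $\zeta_1$ until the time $s^*$ at which it leaves
$\Pi_{t_0}$. By (B1), all the branches $z_j$ continue along it. They remain low, and
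\eqref{relation} persists. By \eqref{low} and the signs of the $n_j$, the right hand
side of \eqref{relation} has modulus at least $2\delta$. Each $z_j$ traces a time
change of a Brownian motion that stays in $P$. If $\mathcal G$ denotes the Green
function of a disc containing $\overline P$, and $m_2$ denotes area, then
$$\delta^2\,\mathbb E s^*\le C\sum_j\mathbb E\int_0^{s^*}|a(z_j)-i|^2|z_j'|^2ds
\le C\sum_j\int_P\mathcal G(z_j(\zeta_1),\cdot)\,|a-i|^2dm_2,$$
where $C$ depends on the number of branches. The last expression is finite, since
$a\in L^4_{\rm loc}$. But the exit time from a half-plane has infinite expectation.
This contradiction shows that $\Ln$ does not exist.

\section{The case when $\M$ contains no line}\label{noline}

Now every pair $(\xi,r)$ is $1$-rough. By Lemma \ref{rough}, there is $c>0$ such that
any lift from $z$ of a path of diameter less than $c$ stays in $B(z,d_E(z)/2)$. So all
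segments can be lifted. Moreover, the lifts of segments of bounded length that start
in a compact subset of $\Omega$ stay in a compact subset of $\Omega$.

Choose $\tau$ so that distinct critical values of $g=\tau b$ have distinct real parts
and distinct imaginary parts. A \emph{descending} or \emph{ascending} line is a lift
under $g$ of a horizontal ray pointing left or right, respectively. The function
$$H=w-\bar zb$$
is holomorphic in $\Omega$, and
$\alpha_\lambda=d(\bar ze^{\lambda b})+\lambda e^{\lambda b}dH$. Therefore, for any two
cycles $\gamma,\tilde\gamma$ in $\Omega$,
\begin{equation}\label{wronski}
\int_\gamma e^{-\lambda g}dz\int_{\tilde\gamma}e^{-\lambda g}dH
=\int_\gamma e^{-\lambda g}dH\int_{\tilde\gamma}e^{-\lambda g}dz.
\end{equation}
This holds for small $\lambda$ because $\mu$ is balanced, and then for all $\lambda$
because both sides are entire. We shall analyse \eqref{wronski} as
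$\lambda\to+\infty$ by the method of steepest descent.

Take a cut. For $z\in P\cap\{f<t_1\}$, let $\chi(z)$ be the value of $1_V$ at the low
points of the descending line from $z$. This is well defined and locally constant off
the ascending lines issuing from critical points. If $\chi(z)\ne1_V(z)$, then $z$ is
reached from $\gamma$ by lifting a segment of length at most $t_1-t_0$. Such points lie
in a fixed compact subset of $\Omega$.

If $\chi$ jumps across an ascending line issuing from a critical point, then one of the
two adjacent descending lines from that point meets $\gamma$. So there are only finitely
many ascending lines with a jump. By Lemma \ref{cut}(iii), there is at least one.
Changing $1_V$ to $\chi$ on $P\cap\{f<t_1\}$, we find that $\gamma$ is homologous in
$\Omega$ to a cycle made of arcs in $\{f\ge t_1\}$ and these ascending lines. Each line
is counted with its jump, the value of $\chi$ on its left minus the value on its right.

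Among the critical values from which these lines issue, let $\zeta_*$ be the one with
least real part. Let $z_j(s)$, where $g(z_j(s))=\zeta_*+s$, be the lines that issue from
it, and let $n_j=\pm1$ be their jumps. At each critical point the jumps add up to zero.
Put
$$X(s)=\sum_jn_jz_j(s),\qquad Y(s)=\sum_jn_jH(z_j(s)).$$
These are convergent Puiseux series near $s=0$, and they vanish at $0$. For small fixed
$s_0>0$, integration by parts gives
$$e^{\lambda\zeta_*}\int_\gamma e^{-\lambda g}dz=\lambda\int_0^{s_0}e^{-\lambda s}X(s)\,ds+O(e^{-\lambda s_0}),$$
and similarly with $dH$ and $Y$ in place of $dz$ and $X$.

Let $\tilde X,\tilde Y$ come from a second cut. By \eqref{wronski}, the Laplace transform
over $[0,s_0]$ of the Puiseux series $X*\tilde Y-Y*\tilde X$ is exponentially small. By
Watson's lemma, all of its coefficients vanish. So for small $s$,
\begin{equation}\label{conv}
\int_0^s\bigl[X(u)\tilde Y(s-u)-Y(u)\tilde X(s-u)\bigr]du=0.
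\end{equation}

Continue this identity in $s$ counterclockwise through the angle $\pi$. Each ascending
line turns into the adjacent descending line on its left. From now on, let $z_j(s)$,
$s>0$, denote these descending lines, so that $g(z_j(s))=\zeta_*-s$. Define $X$ and $Y$
from them by the same formulas, and do likewise for the second cut. Then \eqref{conv}
holds for small $s>0$. The descending lines meet no further critical points, so
\eqref{conv} holds for all $s>0$ by real analyticity.

Each $z_j(s)$ stays in $P$, and its cluster set as $s\to\infty$ is a connected subset of
$E$, hence a point. So $X(s)$ has a limit $X_\infty$. The line $z_j$ ends in $V$ if
$n_j=1$, and outside $V$ if $n_j=-1$. Since $\sum_jn_j=0$, \eqref{low} gives
\begin{equation}\label{sign}
x(X_\infty)\ge\delta>0.
\end{equation}
As $w$ is bounded on $P$ and $b(z_j(s))=\bar\tau(\zeta_*-s)$, we have
$Y(s)=\bar\tau s\overline{X(s)}+O(1)$. Divide \eqref{conv} by $s^2$ and let $s\to\infty$.
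The result is
$$X_\infty\overline{\tilde X_\infty}-\overline{X_\infty}\tilde X_\infty=0.$$
Thus the vectors produced by any two cuts are parallel, and they are non-zero by
\eqref{sign}. Take any cut to produce $\tilde X_\infty$, and then take a cut whose linear
function $x$ vanishes at $\tilde X_\infty$. This contradicts \eqref{sign}. Proposition
\ref{rigid}, and with it Theorem \ref{thm2}, is proved.

\section{The construction of a nearly regular example}

It remains to prove Theorem \ref{thm1}. If $\theta$ does not tend to zero, a measure as
in that theorem would be AD-regular, and hence rectifiable by Theorem \ref{thm2}. So
suppose that $\theta(r)\to0$.

We follow the scheme of \cite{JN}, with one additional step: the discs of the next
generation are strung along circles. This allows the measure to spend arbitrarily many
scales at a fixed small density. For a disc $D=B(z_D,R)$, let $\nu_D$ be the multiple of
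area on $D$ with mass $R$. The calculation in \cite[Lemma 3.1]{JN} gives
\begin{equation}\label{disc}
K*\nu_D(z)=R\,K(z-z_D)\bigl(1-R^2|z-z_D|^{-2}\bigr)_+.
\end{equation}

Put $s_n=4^{-n}/100$, and begin with the unit disc, so that $r_0=1$. Let $D$ be a disc of
generation $n$, with radius $R=r_n$, and write $s=s_n$. From a lattice of squares of side
$\sqrt\pi sR$, select $s^{-2}$ squares whose centres are nearest to $z_D$. Their union has
the same area as $D$, and lies between $(1-3s)D$ and $(1+3s)D$. In each square draw the
concentric circle of radius $sR/2$, and mark $N_n$ equally spaced points on it. The
children of $D$ are the discs centred at these points with radius $r_{n+1}=s^2R/N_n$. We
choose $N_n\ge100$ so large that $\theta(r_{n+1})\le s_{n+1}$.

The centres of generation $n+1$ are $r_{n+1}/s_n$-separated, and the doubles of the
children of $D$ lie in $(1+3s_n)D$. Let $\nu_n$ be the sum of the measures $\nu_D$ over
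generation $n$. These converge weakly to a probability measure $\mu$, with $\mu(2D)=r_n$
for each $D$ of generation $n$. Its support $E$ satisfies $\H(E\cap2D)\le Cr_n$. Counting
squares and children shows that, for $\xi\in E$ and with absolute constants,
$$\mu(B(\xi,r))\asymp\begin{cases}
r^2/r_n,&s_nr_n\le r\le r_n,\\
s_nr,&r_{n+1}/s_n\le r\le s_nr_n,\\
r_{n+1},&r_{n+1}\le r\le r_{n+1}/s_n.
\end{cases}$$
So $\mu$ is $1$-dimensional. If $r_{n+1}\le r\le r_n$, then
$\mu(B(\xi,r))\ge cs_nr\ge c'\theta(r)r$. Also $\H|_E\le C\mu$ has zero lower density at
every point, so $E$ is purely unrectifiable.

To prove \eqref{bdd}, fix $z\notin E$. For $n\ge1$, at most one disc of generation $n$ has
its centre within $r_n/(4s_{n-1})$ of $z$. Call it $D_n$ and put $u_n=K*\nu_{D_n}(z)$, or
put $u_n=0$ if there is no such disc. Let $u_0=K*\nu_0(z)$.

\begin{lem}\label{step}
For all $n\ge0$, $|K*(\nu_{n+1}-\nu_n)(z)-u_{n+1}|\le C\sqrt{s_n}$.
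\end{lem}

\begin{proof}
Write $R=r_n$ and $s=s_n$, and let $D$ be a disc of generation $n$. To turn $\nu_D$ into
the measure of its children, it suffices to move a mass $CsR$ by $CR$, and the rest by
$CsR$. So if $z\notin4D$, the change in the potential at $z$ is at most
$CsR^2/|z-z_D|^2$. By the growth bound for $\mu$, these terms add up to at most $Cs$.

At most one disc $D$ has $z\in4D$, and it is the parent of $D_{n+1}$ if the latter exists.
The integral of $|K|$ over a set of area $S$ is at most $C\sqrt S$. So replacing $D$ by
the union of its squares, with the same density, costs $C\sqrt s$. Replacing a square at
distance $t\ge sR$ from $z$ by its children costs $Cs^3R^2/t^2$, and these terms add up to
at most $Cs\log(1/s)$.

Boundedly many squares remain, and each of them contributes $O(s)$. So do their children
other than $D_{n+1}$. To see this, discard the boundedly many of them within
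$10r_{n+1}/s$ of $z$, each of which contributes $O(s)$. Spread the mass of each of the
others over the corresponding arc of its circle, at a total cost of $C\sum_js/j^2$. What
is left is, up to $O(s)$, a truncated integral of $K$ over a circle with density $s/\pi$.
This is $O(s)$ because $K$ is odd.
\end{proof}

By Lemma \ref{step}, $|T_\mu(1)(z)|\le C+\sum_n|u_n|$. Let $\eps=\dist(z,E)$. If
$r_n\ge\eps$, then $z$ lies within $\eps+3s_nr_n$ of the disc defining $u_n$, and
\eqref{disc} gives $|u_n|\le C(s_n+\eps/r_n)$. If $r_n<\eps$, then \eqref{disc} gives
$|u_n|\le Cr_n/\eps$. The sum of these bounds is at most an absolute constant, and
Theorem \ref{thm1} follows.

\begin{thebibliography}{CMPT}
\bibitem[AAM]{AAM} M. Akman, J. Azzam and M. Mourgoglou, \emph{Absolute continuity of
harmonic measure for domains with lower regular boundaries}, Adv. Math. 345 (2019);
arXiv:1605.07291.
\bibitem[Chr]{Chr} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and
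the Cauchy integral}, Colloq. Math. 60/61 (1990).
\bibitem[CMPT]{CMPT} V. Chousionis, J. Mateu, L. Prat and X. Tolsa,
\emph{Calder\'on-Zygmund kernels and rectifiability in the plane}, Adv. Math. 231 (2012).
\bibitem[CMT]{CMT} P. Chunaev, J. Mateu and X. Tolsa, \emph{A family of singular integral
operators which control the Cauchy transform}, arXiv:1803.02854.
\bibitem[Dav]{Dav} G. David, \emph{Wavelets and singular integrals on curves and surfaces},
Lecture Notes in Math. 1465, Springer, 1991.
\bibitem[DOW]{DOW} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Structure of entropy
solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 170
(2003).
\bibitem[Huo1]{Huo1} P. Huovinen, \emph{Singular integrals and rectifiability of measures
in the plane}, Ann. Acad. Sci. Fenn. Math. Diss. 109 (1997).
\bibitem[Huo2]{Huo2} P. Huovinen, \emph{A nicely behaved singular integral on a purely
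unrectifiable set}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem[JM]{JM} B. Jaye and T. Merch\'an, \emph{The Huovinen transform and rectifiability
of measures}, arXiv:2103.01155.
\bibitem[JN]{JN} B. Jaye and F. Nazarov, \emph{Three revolutions in the kernel are worse
than one}, arXiv:1307.3678.
\bibitem[JN2]{JN2} B. Jaye and F. Nazarov, \emph{Reflectionless measures and the
Mattila-Melnikov-Verdera uniform rectifiability theorem}, arXiv:1307.1156.
\bibitem[JV]{JV} B. Jaye and M. Vempati, \emph{Even singular integral operators that are
well behaved on a purely unrectifiable set}, arXiv:2210.09522.
\bibitem[Leg]{Leg} J.-C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math.
149 (1999).
\bibitem[MP]{MP} J. Mateu and L. Prat, \emph{$L^2$-bounded singular integrals on a purely
unrectifiable set in $\R^d$}, arXiv:1912.11257.
\bibitem[MM]{MM} P. Mattila and M. Melnikov, \emph{Existence and weak-type inequalities for
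Cauchy integrals of general measures on rectifiable curves and sets}, Proc. Amer. Math.
Soc. 120 (1994).
\bibitem[MMV]{MMV} P. Mattila, M. Melnikov and J. Verdera, \emph{The Cauchy integral,
analytic capacity, and uniform rectifiability}, Ann. of Math. 144 (1996).
\bibitem[NTV]{NTV} F. Nazarov, X. Tolsa and A. Volberg, \emph{On the uniform rectifiability
of AD-regular measures with bounded Riesz transform operator: the case of codimension 1},
Acta Math. 213 (2014).
\bibitem[OAI]{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher
codimension}, preprint, September 2026, github.com/openai/math.
\end{thebibliography}

\end{document}
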